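# The order of the free commutative Moufang loop of exponent 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve Manin's problem of determining the order $3^{\delta(n)}$ of the free commutative Moufang loop of exponent 3 on $n$ generators. For every $n$, the number $\delta(n)-n$ is the coefficient of $t^{n-3}$ in
$$(1+t)^n\prod_{j\ge1}(1-t^{2j})(1+t^{2j-1})^n .$$
We also determine all the lower central factors of this loop and give a faithful representation of it in a Grassmann algebra.

## 1. Introduction

A *commutative Moufang loop* (CML) is a commutative loop satisfying $x^2(yz)=(xy)(xz)$. Let $L_n$ be the free CML of exponent 3 on $x_1,\dots,x_n$. By the Bruck–Slaby theorem [Br], it is nilpotent and finite, of order $3^{\delta(n)}$. In his 1972 book on cubic forms, Manin asked for $\delta(n)$ [Ma, Problem 10.2].

### Previous results

The value $\delta(3)=4$ is classical, and $\delta(4)=12$ and $\delta(5)=49$ are due to Bénéteau; see [GS] for the history. Smith [Sm] proposed a formula for all $n$, based on his Triple Argument Hypothesis. That hypothesis was disproved by Sandu for $n\ge9$ and by Grishkov and Shestakov for $n\ge7$.

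The best results known to me are those of Grishkov and Shestakov [GS, Theorems 1.1 and 1.3]:
$$\delta(6)=220,\qquad \delta(7)\in\{1014,\,1035\}.$$
They showed that $L_n$ embeds in the loop of units of a commutative alternative algebra for $n\le6$, and that $L_7$ does so if and only if $\delta(7)=1014$. They conjectured that $L_7$ has no such embedding [GS, Conjecture 1.2]. For $n\le6$ they also solved Smith's problem of finding a faithful exterior algebra representation of $L_n$.

A preprint of Sandu [Sa, Corollary 6.6] asserts that every CML embeds in an alternative algebra. Together with [GS], this would give $\delta(7)=1014$. I have not verified that assertion and do not use it. I know of no earlier determination of $\delta(n)$ for any $n\ge8$.

### New results

Let $L_n=L_n^{(0)}\supseteq L_n^{(1)}\supseteq\cdots$ be the lower central series. The symbol $[t^k]$ denotes extraction of a coefficient.

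**Theorem A.** *For all $n\ge1$ and $m\ge0$,*
$$\dim_{\mathbb F_3}L_n^{(m+1)}/L_n^{(m+2)}=[z^{2m+3}q^m]\ \prod_{j\ge1}(1-q^j)\prod_{j\ge0}(1+zq^j)^n .$$
*Consequently*
$$\delta(n)=n+[t^{n-3}]\ (1+t)^n\prod_{j\ge1}(1-t^{2j})(1+t^{2j-1})^n .$$

The first values are:

| $n$ | 3 | 4 | 5 | 6 | 7 | 8 | 9 | 10 |
|---|---|---|---|---|---|---|---|---|
| $\delta(n)$ | 4 | 12 | 49 | 220 | 1014 | 4760 | 22740 | 110226 |

The free CML on $n$ generators without an exponent condition has associator subloop isomorphic to $L_n^{(1)}$ [GS, §1]. That subloop therefore has order $3^{\delta(n)-n}$.

Let $G$ be the Grassmann algebra over $\mathbb F_3$ on generators $\xi_i^{(j)}$, for $1\le i\le n$ and $j\ge0$. Let $a\mapsto a'$ be the even derivation sending $\xi_i^{(j)}$ to $\xi_i^{(j+1)}$. Define a bilinear product on $G$ by
$$a\circ b=\begin{cases}ab&\text{if $a$ or $b$ is even,}\\ a'b-ab'&\text{if $a$ and $b$ are odd.}\end{cases}$$
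This is Shestakov's commutative alternative algebra [Sh], which was used for the lower bounds in [GS].

**Theorem B.** *For every $n$, the assignment $x_i\mapsto1+\xi_i^{(0)}$ embeds $L_n$ in the loop of units of $(G,\circ)$.*

This solves Smith's representation problem for all $n$ and disproves [GS, Conjecture 1.2].

### The method

The method is related to work of Elduque [El]. He recovers a commutative alternative coordinate algebra from certain Lie superalgebras of characteristic 3. For Shestakov's superalgebra $B(\Gamma,D,0)=\Gamma\oplus\Gamma u$, he computes that the even inner derivations are vector fields [El, §4]:
$$[l_{au},l_{bu}](c)=ab\,D(c),\qquad [l_{au},l_{bu}](cu)=D(abc)\,u .$$

We coordinatize the graded algebra of $L_n$. Using only associator identities, we construct a commutative associative ring of operators that plays the role of $\Gamma$. Inner derivations act on this ring like the vector fields $ab\,D$ (§3). This gives a small spanning set (§4), whose relations we determine (§5). Comparison with $G$ shows that there are no further relations (§6).

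**Conventions.** Throughout, $K$ is an algebraic closure of $\mathbb F_3$. A *ternary algebra* is a vector space with an alternating trilinear product $[x,y,z]$. Since the characteristic is not 2, a multilinear map is alternating as soon as it changes sign under a generating set of transpositions. For operators, $[A,B]=AB-BA$ and $\{A,B\}=AB+BA$.

## 2. From loops to ternary algebras

Let $M$ be a CML of exponent 3, with associator $(x,y,z)=(xy\cdot z)(x\cdot yz)^{-1}$. Put $M^{(0)}=M$, and let $M^{(k+1)}$ be generated by $(M^{(k)},M,M)$. We use the following classical facts [Br, Chapter VIII]; see also [GS, §§1–3].

1. The subloops $M^{(k)}$ are normal, their successive quotients are $\mathbb F_3$-spaces, and $(M^{(i)},M^{(j)},M^{(k)})\subseteq M^{(i+j+k+1)}$.
2. The associator makes $\operatorname{gr}M=\bigoplus_k M^{(k)}/M^{(k+1)}$ a ternary algebra. It is generated by $M/M^{(1)}$ and satisfies
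$$[[x,y,z],b,c]=[[x,b,c],y,z]+[[y,b,c],z,x]+[[z,b,c],x,y].\tag{F}$$
3. (Bruck–Slaby.) If $M$ is generated by $n\ge2$ elements, then $M^{(n-1)}=1$.

We give $M^{(k)}/M^{(k+1)}$ degree $2k+1$. In any ternary algebra, define Bruck's functions recursively by $f(x,y,z)=[x,y,z]$ and
$$f(x,y,z;a_1,\dots,a_m)=[\,f(x,y,a_m;a_1,\dots,a_{m-1}),\,a_m,\,z\,].$$
Thus $f(x,y,z;a)=[[x,y,a],a,z]$ and $f(x,y,z;a,c)=[[[x,y,a],a,c],c,z]$. Consider the identities
$$f(x,y,y;a_1,\dots,a_m)=0\qquad(m\ge1).\tag{B}$$
They say that $f$ is alternating in $x,y,z$.

These identities go back to Bruck. We need them for inhomogeneous arguments and after extension of scalars, so we include a proof. It uses Higman's familiar argument of deleting generators.

**Lemma 2.1.** *The algebra $K\otimes\operatorname{gr}M$ satisfies (B).*

*Proof.* Let $g$ be the full linearization of $f(x,y,y;a_1,\dots,a_m)$. It has $d=2m+3$ variables. Identifying variables in $g$ gives back $2^{m+1}$ times the original polynomial. So it suffices to show that $g$ vanishes on homogeneous elements of $\operatorname{gr}M$.

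Let $H=L_d$. The expression in (B) has $m+1$ brackets and involves only $m+2$ elements. By Bruck–Slaby, it vanishes on all elements of degree one in $\operatorname{gr}H$. By polarization, so does $g$. Read $g(x_1,\dots,x_d)$ as a product $w\in H$ of iterated associators, with any bracketing of the product. Then $w\in H^{(m+2)}$.

Call an iterated associator of generators *full* if it involves every $x_i$. Let $p_i$ be the endomorphism of $H$ that kills $x_i$ and fixes the other generators. Every $p_i$ kills $w$ and all full associators.

Suppose that $v\in H^{(k)}$ is killed by every $p_i$. Its class in $H^{(k)}/H^{(k+1)}$ is fixed by $\prod_i(1-p_i)$. This operator fixes full monomials and annihilates all other monomials. Hence there is a product $v_0$ of full associators, each with $k$ brackets, such that $vv_0^{-1}\in H^{(k+1)}$. The element $vv_0^{-1}$ is again killed by every $p_i$. Since $H$ is nilpotent, repetition shows that $w$ lies in the subloop generated by full associators with at least $m+2$ brackets.

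Now substitute $y_i\in M^{(k_i)}$ for $x_i$, and put $k=\sum k_i$. By fact 1, $w(y_1,\dots,y_d)\in M^{(k+m+2)}$. The value of $g$ on the classes of the $y_i$ is the class of this element in $M^{(k+m+1)}/M^{(k+m+2)}$, so it is zero. ∎

Fix an $n$-dimensional $K$-space $V$. Let $T$ be the free ternary algebra on $V$ subject to (F) and (B). It is graded, with $V$ in degree one, and $T=V\oplus T^+$, where $T^+=[T,T,T]$. A choice of basis in $V$ gives a graded surjection
$$T\longrightarrow K\otimes\operatorname{gr}L_n.\tag{2.1}$$
We shall prove that it is an isomorphism.

## 3. The coordinate ring

For $a,b\in T$, put $D_{a,b}x=[x,a,b]$. Identity (F) says that $D_{a,b}$ is a derivation. Hence
$$[D_{a,b},D_{c,d}]=D_{[c,a,b],d}+D_{c,[d,a,b]}.\tag{3.1}$$
The case $m=1$ of (B) says that $D_{a,b}^2=0$. Linearizing gives
$$D_{a,y}D_{a,z}=-D_{a,z}D_{a,y}.\tag{3.2}$$
Since $2=-1$, we obtain
$$f(x,y,z;a)=D_{a,y}D_{a,z}\,x=-[D_{a,y},D_{a,z}]\,x.\tag{3.3}$$
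In particular, $x\mapsto f(x,y,z;a)$ is a derivation.

The key fact is that, in the free algebra, $f(x,y,z;a)$ depends only on $a$ and the product $[x,y,z]$.

**Proposition 3.1.** *For each $a\in T$ there is a linear operator $Q_a$ on $T^+$ such that*
$$Q_a[x,y,z]=f(x,y,z;a)\qquad\text{for all }x,y,z\in T.$$

*Proof.* Let $\mathcal A$ be the free ternary algebra on $V$, with no identities besides alternation. Then $\mathcal A=V\oplus\mathcal A^+$, and the product identifies $\Lambda^3\mathcal A$ with $\mathcal A^+$. Write $T=\mathcal A/N$, and denote images in $T$ by bars. Since $f(x,y,z;a)$ is alternating on $T$, there is a linear map
$$\widetilde Q:\mathcal A^+\to T^+,\qquad [x,y,z]\mapsto f(\bar x,\bar y,\bar z;a).$$
We must show that $\widetilde Q(N)=0$.

The space $N$ is spanned by $[N,\mathcal A,\mathcal A]$ and the values of the relations (B) and (F). Clearly $\widetilde Q$ kills $[N,\mathcal A,\mathcal A]$. It sends $f(x,y,y;a_1,\dots,a_m)$ to $f(\bar x,\bar y,\bar y;\bar a_1,\dots,\bar a_m,a)$, which is zero. It remains to treat (F).

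Consider multilinear maps $\Phi(x,y,z;b,c)$ on $T$ that are alternating in the first three arguments and in the last two. Define an operator $\pi$ on these maps by
$$(\pi\Phi)(x,y,z;b,c)=\Phi(x,b,c;y,z)+\Phi(y,b,c;z,x)+\Phi(z,b,c;x,y).$$
Let $\Sigma\Phi$ be the signed sum of $\Phi$ over the ten $(3,2)$-shuffles of its arguments. The three permutations in $\pi$ are even, so $\Sigma\pi=3\Sigma=0$. If $\Phi$ is alternating in all five arguments, then $\Sigma\Phi=10\Phi=\Phi$.

Now take
$$\Phi(x,y,z;b,c)=f([x,y,z],b,c;a),\qquad \Psi(x,y,z;b,c)=[f(x,y,z;a),b,c].$$
The map $\widetilde Q$ sends the relation (F) to $\Delta=\Phi-\pi\Phi$. The derivation property in (3.3) gives $\Phi=\pi\Psi$. Therefore $\Sigma\Delta=0$.

On the other hand, $\Phi(x,y,b;b,c)=f(x,y,c;b,a)$, which is alternating in $x,y,c$. Hence
$$\Delta(x,y,b;b,c)=f(x,y,c;b,a)-f(x,c,y;b,a)+f(y,c,x;b,a)=3f(x,y,c;b,a)=0.$$
So $\Delta$ is alternating in all five arguments, and $\Delta=\Sigma\Delta=0$. ∎

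By definition,
$$Q_cQ_a[x,y,z]=f(x,y,z;a,c).\tag{3.4}$$
The next lemma is therefore Bruck's symmetry of $f$ in its last arguments. We derive it from (F) and (B).

**Lemma 3.2.** *The operators $Q_a$ commute with one another.*

*Proof.* Fix $a,c\in T$, and write $E=D_{a,c}$, $A_y=D_{a,y}$ and $C_y=D_{c,y}$. By (3.2), $E$ anticommutes with every $A_y$ and every $C_y$. Thus
$$f(x,y,z;a,c)=EC_zA_y\,x,\qquad f(x,y,z;c,a)=-f(x,z,y;c,a)=EA_yC_z\,x.$$
We must show that $X(y,z)=E[A_y,C_z]$ vanishes. By these formulas and (B), it is skew-symmetric in $y,z$.

Formula (3.1) gives two expansions:
$$[A_y,C_z]=-D_{Ey,z}+C_{[z,a,y]},\qquad [C_z,A_y]=D_{Ez,y}+A_{[y,c,z]}.$$
Take anticommutators with $E$, which commutes with $[A_y,C_z]$. We obtain
$$2X(y,z)=-\{E,D_{Ey,z}\},\qquad 2X(y,z)=-\{E,D_{Ez,y}\}.$$
So $X$ is also symmetric in $y,z$, and $X=0$. ∎

Let $\mathcal R\subseteq\operatorname{End}(T^+)$ be the commutative unital algebra generated by all $Q_a$ with $a\in T$. For $F\in\mathcal R$, put $\partial_{b,c}F=[D_{b,c},F]$. Since $D_{b,c}$ is a derivation of $T$ and $Q_a$ is quadratic in $a$,
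$$\partial_{b,c}Q_a=Q_{a+e}-Q_a-Q_e,\qquad\text{where } e=[a,b,c].$$
Thus $\partial_{b,c}$ is a derivation of $\mathcal R$, and
$$\partial_{a,c}Q_a=0.\tag{3.5}$$

**Lemma 3.3.** *Let $F\in\mathcal R$.*

*(a) The element $(\partial_{b,c}F)[x,y,z]$ is alternating in $b,c,x,y,z\in T$.*

*(b) For $a,y,z\in T$, we have $\partial_{a,y}\partial_{a,z}F=Q_a\cdot\partial_{y,z}F$.*

*Proof.* (a) By the Leibniz rule and the commutativity of $\mathcal R$, we may assume that $F=Q_a$. It is enough to check vanishing at $z=b$. By (3.4) and Lemma 3.2,
$$(\partial_{b,c}Q_a)[x,y,b]=f(x,y,c;a,b)-f(x,y,c;b,a)=0.$$

(b) By (3.3), $D_{a,y}D_{a,z}=Q_aD_{y,z}$ on $T^+$. Taking commutators with $F$ gives
$$\partial_{a,y}\partial_{a,z}F+(\partial_{a,z}F)D_{a,y}+(\partial_{a,y}F)D_{a,z}=Q_a\cdot\partial_{y,z}F.$$
The second and third terms vanish by (a), because the argument $a$ is repeated. ∎

## 4. A spanning set

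For $j\ge1$ and $a,u_1,\dots,u_{2j-2}\in V$, define
$$E_j(a;u_1,\dots,u_{2j-2})=\partial_{u_1,u_2}\cdots\partial_{u_{2j-3},u_{2j-2}}Q_a.$$
In particular $E_1(a)=Q_a$. The operator $E_j$ raises degrees by $2j$. Let $R$ be the unital algebra generated by these operators, and let $I$ be the ideal of $R$ that they generate. Put $I^0=R$. Every $I^r$ is stable under $\partial_{b,c}$ for $b,c\in V$.

**Lemma 4.1.** *$T^+=R\,[V,V,V]$.*

*Proof.* Identity (F) can be written as
$$D_{[x,y,z],b}=D_{y,z}D_{x,b}+D_{z,x}D_{y,b}+D_{x,y}D_{z,b}.$$
By induction on degree, every $D_{u,v}$ lies in the associative algebra generated by the $D_{b,c}$ with $b,c\in V$. So it suffices to show that these latter operators preserve $R[V,V,V]$. Since $D_{b,c}F=\partial_{b,c}F+FD_{b,c}$, we only need
$$[[x,y,z],b,c]\in R[V,V,V]\qquad\text{for }x,y,z,b,c\in V.$$
At $z=b$, this element equals $Q_b[x,y,c]$. Modulo $R[V,V,V]$, it is therefore alternating in all five arguments. By (F), it is then congruent to three times itself, which is zero. ∎

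**Lemma 4.2.** *Modulo $I^2$, the operator $E_j(a;u_1,\dots,u_{2j-2})$ is alternating in the $u_i$.*

*Proof.* Let $F\in I$. By Lemma 3.3(b), $\partial_{v_1,v_2}\partial_{v_3,v_4}F$ is alternating in $v_1,\dots,v_4\in V$ modulo $I^2$. Apply this to each adjacent pair of derivations in $E_j$. The remaining derivations preserve $I$ and $I^2$. ∎

Let $\mu=(\mu_1,\mu_2,\dots)$ be a finitely supported sequence of nonnegative integers. Put
$$r=\sum_j\mu_j,\qquad m=\sum_j j\mu_j,\qquad s=3+2(m-r).\tag{4.1}$$
Let $j_1\le\dots\le j_r$ be the list in which each $j$ occurs $\mu_j$ times. Define
$$\Theta_\mu:V^r\times V^s\longrightarrow I^rT^+/I^{r+1}T^+$$
by
$$\Theta_\mu(a_1,\dots,a_r;u_1,\dots,u_s)=E_{j_1}(a_1;\dots)\cdots E_{j_r}(a_r;\dots)\,[u_{s-2},u_{s-1},u_s].$$
Here $u_1,\dots,u_{s-3}$ fill the unmarked places in order.

The values of $\Theta_\mu$ have degree $2m+3$. The map is quadratic in each $a_i$ and linear in each $u_k$. By Lemma 4.1, the values of the $\Theta_\mu$ with $\sum\mu_j=r$ span $I^rT^+/I^{r+1}T^+$.

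**Proposition 4.3.** *The map $\Theta_\mu$ is symmetric in $a_i,a_k$ whenever $j_i=j_k$. It vanishes whenever $a_1,\dots,a_r,u_1,\dots,u_s$ are linearly dependent.*

*Proof.* First, $\Theta_\mu$ is alternating in all the $u_k$. Indeed, Lemma 4.2 gives alternation within each factor $E_j$. A factor with $j\ge2$ can be moved next to $[u_{s-2},u_{s-1},u_s]$. Lemma 3.3(a) then allows its first linear argument to be exchanged with $u_s$, with a change of sign.

Suppose that $j_i=j_k$. Interchanging the two commuting factors interchanges $a_i$ with $a_k$, and also interchanges two blocks of $u$'s of the same even length. The latter permutation is even. This proves the symmetry.

Next, $\Theta_\mu=0$ whenever some $u_k$ equals some $a_i$. By alternation we may choose the position of $u_k$. If $j_i=1$, use $Q_a[a,y,z]=0$. If $j_i\ge2$, use (3.5).

It follows that $\Theta_\mu$ vanishes when some $u_k$ is a linear combination of the other arguments. The remaining case is that one of the $a_i$, say $a_1$, is a linear combination of the other $a_i$.

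Fix all arguments except $a_1$ and $u_1$. Write the resulting map as $H(a_1,a_1,u_1)$, where $H$ is trilinear and symmetric in its first two places. We have shown that $H(a,a,a)=0$ for all $a$, and that $H(\cdot,\cdot,a_i)=0$ for $i\ge2$. Linearizing the first identity over the infinite field $K$ gives
$$H(a_1,a_1,u_1)=-2H(a_1,u_1,a_1).$$
The right side is zero when $a_1$ lies in the span of $a_2,\dots,a_r$. ∎

## 5. Polynomial maps that vanish on dependent vectors

Keep the notation (4.1), and put $l=r+s$. Write $\Lambda^\mu V=\bigotimes_j\Lambda^{\mu_j}V$. Define
$$\omega(a;u)=(a_1\wedge\dots\wedge a_r\wedge u_1\wedge\dots\wedge u_s)\otimes\bigotimes_j\Big(\bigwedge_{i:\,j_i=j}a_i\Big)\ \in\ \Lambda^lV\otimes\Lambda^\mu V.$$
Let $P_\mu$ be the span of the values of $\omega$.

Call a polynomial map on $V^r\times V^s$ *admissible* if it is homogeneous quadratic in each $a_i$, linear in each $u_k$, and has the two properties in Proposition 4.3. The map $\omega$ is admissible. We show that it is universal.

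**Proposition 5.1.** *Every admissible map to a finite-dimensional vector space is the composite of $\omega$ with a linear map on $P_\mu$. Moreover,*
$$\dim P_\mu=\sum_S(-1)^{|S|}\binom n{l+|S|}\prod_{j\ge1}\binom n{\mu_j-\mathbf 1_S(j)},\tag{5.1}$$
*where $S$ runs over the finite sets of positive integers, $\mathbf 1_S$ is the indicator function, and $\binom n{-1}=0$.*

We use two standard facts, valid in every characteristic. Let $\mathbb S_\nu$ be the Schur functor with character $s_\nu$, normalized so that $\mathbb S_{(k)}=\operatorname{Sym}^k$ and $\mathbb S_{(1^k)}=\Lambda^k$.

* **(S1)** A tensor product of exterior powers has a functorial filtration whose factors are Schur functors, with the same multiplicities as in characteristic zero. This follows from Boffi's universal Littlewood–Richardson rule [Bo]; see also [BLV, §2].
* **(S2)** Let $X$ be the Grassmannian of $l$-dimensional subspaces of $V$, and let $\mathcal Q$ be the dual of its tautological subbundle. If $\nu$ has at most $l$ rows, the natural map $\mathbb S_\nu V^*\to H^0(X,\mathbb S_\nu\mathcal Q)$ is an isomorphism. Otherwise $\mathbb S_\nu\mathcal Q=0$. This is the Borel–Weil description of Schur modules as induced modules [We, (4.1.10)], combined with transitivity of induction; see also [BLV, §§2–3].

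*Proof.* If $l>n$, every admissible map vanishes and both sides of (5.1) are zero. Assume that $l\le n$.

Let $\mathcal F(V)$ be the space of scalar-valued admissible maps. Composition with $\omega$ gives a linear map
$$\omega^*:(\Lambda^lV\otimes\Lambda^\mu V)^*\longrightarrow\mathcal F(V),$$
whose image is isomorphic to $P_\mu^*$. The first assertion amounts to the surjectivity of $\omega^*$.

*Step 1: a space $U$ of dimension $l$.* Any $\Theta\in\mathcal F(U)$ vanishes on the zero set of the irreducible polynomial $\det(a_1,\dots,a_r,u_1,\dots,u_s)$. Hence $\Theta=\det\cdot\,g$. Comparing degrees shows that $g$ is independent of the $u_k$ and multilinear in the $a_i$. The symmetry of $\Theta$ makes $g$ alternating in each block $\{a_i:j_i=j\}$. Thus $\omega^*$ is an isomorphism for $U$.

*Step 2: restriction to subspaces.* Let $\mathcal E=\Lambda^l\mathcal Q\otimes\Lambda^\mu\mathcal Q$. By Step 1, the restriction of $\Theta\in\mathcal F(V)$ to an $l$-dimensional subspace $U$ is an element of the fibre of $\mathcal E$ at $U$. In a local frame of the tautological bundle, its coefficients are regular functions of $U$. We obtain a map
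$$\mathcal F(V)\longrightarrow H^0(X,\mathcal E).$$
It is injective, since any $l$ vectors lie in some $U$. Its composite with $\omega^*$ is the natural map
$$\alpha:\Lambda^lV^*\otimes\Lambda^\mu V^*\longrightarrow H^0(X,\mathcal E).$$

*Step 3: $\alpha$ is surjective.* Let $(F_i)$ be a filtration of the functor $\Lambda^l\otimes\Lambda^\mu$ as in (S1). For a step with $F_i/F_{i-1}=\mathbb S_\nu$, there is a commutative diagram with exact rows
$$\begin{array}{ccccccccc}
0&\to&F_{i-1}V^*&\to&F_iV^*&\to&\mathbb S_\nu V^*&\to&0\\
&&\downarrow&&\downarrow&&\downarrow\\
0&\to&H^0(F_{i-1}\mathcal Q)&\to&H^0(F_i\mathcal Q)&\to&H^0(\mathbb S_\nu\mathcal Q).
\end{array}$$
The right vertical map is onto by (S2). Hence the last map in the bottom row is onto. By induction on $i$, so is the middle vertical map.

Therefore $\alpha$ is surjective. By Step 2, $\omega^*$ is surjective and $P_\mu^*\cong H^0(X,\mathcal E)$. The diagram also shows that $\dim P_\mu$ is the sum of $\dim\mathbb S_\nu V$ over those factors of the filtration for which $\nu$ has at most $l$ rows.

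*Step 4: the dimension.* We use standard identities for symmetric functions [Mac, Chapter I]. Write $\prod_je_{\mu_j}=\sum_\rho c_\rho s_\rho$, where $|\rho|=r\le l$. By Pieri's rule, the only constituent of $e_ls_\rho$ with at most $l$ rows is $s_{\rho+(1^l)}$. Expanding its dual Jacobi–Trudi determinant along the first row gives
$$s_{\rho+(1^l)}=\sum_{k\ge0}(-1)^ke_{l+k}\,s_{\rho/(k)}.$$
Adjoining one variable $z$ in the identity $\sum c_\rho s_\rho=\prod e_{\mu_j}$ gives
$$\sum_\rho c_\rho\sum_{k\ge0}z^ks_{\rho/(k)}=\prod_j(e_{\mu_j}+z\,e_{\mu_j-1}).$$
Consequently
$$\sum_\rho c_\rho s_{\rho+(1^l)}=\sum_S(-1)^{|S|}e_{l+|S|}\prod_je_{\mu_j-\mathbf 1_S(j)}.$$
Evaluating at $n$ variables equal to 1 proves (5.1). ∎

Propositions 4.3 and 5.1 give, for each $r\ge0$, a surjection
$$\theta_r:\bigoplus_{\mu:\ \sum\mu_j=r}P_\mu\longrightarrow I^rT^+/I^{r+1}T^+,\qquad \omega(a;u)\mapsto\Theta_\mu(a;u).\tag{5.2}$$

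## 6. The Grassmann model and the proofs of the theorems

The algebra $(G,\circ)$ is commutative and alternative [Sh], [GS, §2]. The product used in [GS] is the same as ours. For odd $a,b,c$, its associator is
$$(a\circ b)\circ c-a\circ(b\circ c)=a'bc-2ab'c+abc'=(abc)'.\tag{6.1}$$
Thus the odd part of $G$ is a ternary algebra under $[a,b,c]=(abc)'$.

Grade $G$ by the length of monomials. The product $\circ$ respects this grading, and every monomial of positive length has $\circ$-cube zero. Cubing is additive, because any two elements generate a commutative associative subalgebra of characteristic 3. Hence $(1+a)^{\circ3}=1$ for all $a\in G_{\ge1}$.

The units of an alternative algebra form a Moufang loop. So $1+G_{\ge1}$ is a CML of exponent 3, and there is a homomorphism
$$\rho:L_n\to1+G_{\ge1},\qquad x_i\mapsto1+\xi_i^{(0)}.$$

For $a\in G_{\ge i}$, $b\in G_{\ge j}$ and $c\in G_{\ge k}$, with $i,j,k\ge1$, the definition of the loop associator gives
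$$(1+a,1+b,1+c)\equiv1+(a\circ b)\circ c-a\circ(b\circ c)\pmod{G_{\ge i+j+k+1}}.$$
It follows that $\rho(L_n^{(k)})\subseteq1+G_{\ge2k+1}$. Taking the component of length $2k+1$ defines a graded homomorphism of ternary algebras
$$\operatorname{gr}\rho:\operatorname{gr}L_n\to G_{\rm odd}.$$

Put $G_K=K\otimes G$. Composing with (2.1), we obtain $\psi:T\to G_K$. This map identifies $V$ with the span of the $\xi_i^{(0)}$. From now on, all products in $G_K$ are Grassmann products.

**Proposition 6.1.** *The map $\psi$ is injective, and every $\theta_r$ is an isomorphism.*

*Proof.* First, differentiation is injective on elements of positive length. Indeed, the component of length $d\ge1$ is $\Lambda^d(V\otimes K[t])$. Antisymmetrization embeds it in $V^{\otimes d}\otimes K[t_1,\dots,t_d]$. There differentiation becomes multiplication by $t_1+\dots+t_d$, which is injective.

By (6.1), there is therefore a unique graded linear map $\lambda:T^+\to G_K$ with $\lambda(w)'=\psi(w)$. It satisfies
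$$\lambda[x,y,z]=\psi(x)\psi(y)\psi(z).$$
For $a,b,c\in V$ and $w\in T^+$, we have
$$\lambda(D_{b,c}w)=bc\,\lambda(w)',\qquad \lambda(Q_aw)=a'a\,\lambda(w).\tag{6.2}$$
The first formula is immediate. The second follows from $(xya)'az=a'a\,xyz$, which holds for odd elements because $a^2=0$.

Suppose that an operator $F\in R$ corresponds under $\lambda$ to multiplication by an even element $g$. By (6.2), $\partial_{b,c}F$ then corresponds to multiplication by $bc\,g'$.

Let $J$ be the ideal of $G_K$ generated by the $\xi_i^{(j)}$ with $j\ge1$. Differentiation preserves every power of $J$. By induction on $j$, the operator $E_j(a;u_1,\dots,u_{2j-2})$ corresponds to multiplication by an element congruent to
$$u_1\cdots u_{2j-2}\,a^{(j)}a\pmod{J^2},$$
where $a^{(j)}$ is the $j$-th derivative of $a$. Hence $\lambda$ induces maps
$$\lambda_r:I^rT^+/I^{r+1}T^+\to J^r/J^{r+1},$$
and
$$\lambda_r\Theta_\mu(a;u)=\pm\,a_1\cdots a_r\,u_1\cdots u_s\,a_1^{(j_1)}\cdots a_r^{(j_r)}.\tag{6.3}$$
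The sign depends only on $\mu$.

Counting the generators of each differentiation order gives a decomposition
$$J^r/J^{r+1}\cong\bigoplus_{\mu:\ \sum\mu_j=r}\Lambda(V)\otimes\Lambda^\mu V.$$
In this decomposition, the right side of (6.3) is $\pm\omega(a;u)$. So $\lambda_r\theta_r$ is, up to sign, the inclusion of each $P_\mu$ in its own direct summand. In particular it is injective. Since $\theta_r$ is surjective, $\theta_r$ is an isomorphism and $\lambda_r$ is injective.

Finally, $I^rT^+$ lies in degrees at least $2r+3$, so $\bigcap_rI^rT^+=0$. Hence $\lambda$ is injective, and so is $\psi$ on $T^+$. As $\psi$ is graded and injective on $V$, it is injective on $T$. ∎

The injective map $\psi$ factors through the surjection (2.1). We conclude:

**Corollary 6.2.** *The map $\operatorname{gr}\rho$ is injective, and $K\otimes\operatorname{gr}L_n$ is the free ternary algebra on $n$ generators defined by (F) and (B).*

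**Proof of Theorem B.** Let $1\ne v\in L_n$. Since $L_n$ is nilpotent, $v\in L_n^{(k)}\setminus L_n^{(k+1)}$ for some $k$. By Corollary 6.2, the component of $\rho(v)$ of length $2k+1$ is nonzero. So $\rho$ has trivial kernel. ∎

**Proof of Theorem A.** By Proposition 6.1 and Corollary 6.2,
$$\dim L_n^{(m+1)}/L_n^{(m+2)}=\sum_{\mu:\ \sum j\mu_j=m}\dim P_\mu.$$
Insert (5.1), noting that $l=2m+3-r$. Put $\nu_0=l+|S|$, and put $\nu_j=\mu_j-\mathbf 1_S(j)$ for $j\ge1$. The sum becomes
$$\sum_{S,\nu}(-1)^{|S|}\prod_{j\ge0}\binom n{\nu_j},$$
taken over all finite sets $S$ of positive integers and all sequences of nonnegative integers $\nu_j$ with
$$\sum_{j\ge0}\nu_j=2m+3,\qquad \sum_{j\ge1}j\nu_j+\sum_{j\in S}j=m.\tag{6.4}$$
This is the coefficient of $z^{2m+3}q^m$ in $\prod_{j\ge1}(1-q^j)\prod_{j\ge0}(1+zq^j)^n$, which proves the first formula.

Now sum over $m\ge0$. Eliminating $m$ from (6.4) leaves the single condition
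$$(n-\nu_0)+\sum_{j\ge1}(2j-1)\nu_j+\sum_{j\in S}2j=n-3.$$
Since $\binom n{\nu_0}=\binom n{n-\nu_0}$, the total is
$$[t^{n-3}]\ (1+t)^n\prod_{j\ge1}(1-t^{2j})(1+t^{2j-1})^n.$$
Adding $\dim L_n/L_n^{(1)}=n$ gives the formula for $\delta(n)$. ∎

**Example.** For $n=7$, the lower central factors have dimensions $7,35,224,440,273,35$, with sum $1014$. This agrees with the dimension of the Grassmann model computed in [GS]. For $n=8$, the dimensions are $8,56,504,1560,1848,728,56$, with sum $4760$.
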